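# On the bubbling problem for $G_2$–instantons in multiplicity one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth $\mathrm{SU}(2)$ instantons on a manifold with a coclosed $G_2$–structure can bubble with multiplicity one along an unobstructed associative submanifold, with smooth limit, only if a *linear* Dirac operator on that submanifold has a kernel. This is the condition predicted by Donaldson and Segal. In particular, the branched spinors which occur as limits of generalized Seiberg–Witten monopoles do not arise from such bubbling. We deduce that, at unobstructed instantons, this kind of bubbling is confined to a countable union of hypersurfaces in the space of coclosed $G_2$–structures.

## 1 Introduction

The compactness theorems of Taubes [Tau13], Haydys and Walpuski [HW15], and Walpuski and Zhang [WZ21] describe unbounded sequences of solutions of generalized Seiberg–Witten equations. For the equation with two spinors, the limit is a $\mathbf Z_2$ harmonic spinor: it is defined only up to sign, and the sign may change around its zero set. These equations are meant to compensate for the bubbling of $G_2$–instantons along associative submanifolds [DS11; Hay17; DW19]. Near an associative, the instanton equation is itself a generalized Seiberg–Witten equation with an infinite-dimensional representation [Hay12]. In the lowest charge, it leads to the same hyperkähler quotient $\mathbf H/\pm1$.

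One might therefore expect branched spinors to appear in the bubbling of instantons as well. That would be a serious obstacle to generic compactness, since it is not known whether branched spinors with arbitrary singular sets disappear for generic parameters. We show that, for smooth instantons, branching is impossible. Bubbling in multiplicity one is thus governed by a linear operator, and it can be proved to be a codimension one phenomenon.

### 1.1 Instantons, associatives, and Dirac operators

**Definition 1.1.** A **coclosed $G_2$–structure** on an oriented $7$–manifold $Y$ is a positive $3$–form $\phi$ such that $\psi:=*\phi$ is closed. We refer to it by $\psi$. A connection $A$ on an $\mathrm{SU}(2)$–bundle is an **instanton** if $F_A\wedge\psi=0$; equivalently, if $*(F_A\wedge\phi)=-F_A$. If $Y$ is closed, an instanton $B$ is **unobstructed** if every solution of $d_Ba\wedge\psi=0$ is of the form $d_B\xi$.

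Let $P\subset Y$ be a closed, connected, embedded associative submanifold. Identify a neighborhood of $P$ with a neighborhood of the zero section in the normal bundle $\pi\colon N\to P$, using the exponential map. Denote the fiber coordinate by $y$ and set $r:=|y|$.

The form $\phi$ identifies $TP$ with $\Lambda^+N$. Hence a positive orthonormal frame $(e_i)$ of $P$ gives complex structures $I_i$ on $N$ and self-dual forms $\omega_i=\langle I_i\cdot,\cdot\rangle$. Choose a metric connection $\nabla$ on $N$ which induces the Levi-Civita connection on $TP$. It splits $TN$ into horizontal and vertical parts, and

$$\psi=\mathrm{vol}_N-\sum_i *e^i\wedge\omega_i+O(r).\tag{1.2}$$

The part of $\psi$ with three horizontal factors is $-\mathrm{vol}_P\wedge(Ty)^\flat+O(r^2)$ for some $T\in\mathrm{End}(N)$. The linearized associative equation is then $\sum I_i\nabla_i\nu+T\nu=0$. This equation is self-adjoint because $d\psi=0$, so $T$ is symmetric.

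Changing $\nabla$ changes $T$ by an arbitrary section of $\Lambda^+N\otimes\Lambda^-N=S^2_0N$. Therefore there is a unique $\nabla$ for which $T$ is multiplication by a function $f$. We always use this connection. If $\phi$ is torsion-free, then $f=0$ [McL98].

**Definition 1.3.** $P$ is **unobstructed** if $\mathcal F:=\sum I_i\nabla_i+f$ is injective on $\Gamma(N)$. Given a connection $B$ on an $\mathrm{SU}(2)$–bundle $E$ and a spin structure $\mathfrak s$ on $P$ with spinor bundle $S_{\mathfrak s}$, set

$$W_{\mathfrak s}:=\mathrm{Re}(S_{\mathfrak s}\otimes E|_P)\quad\text{and}\quad D_{B,\mathfrak s}:=\sum_i I_i\nabla_{B,i}+f\colon\Gamma(W_{\mathfrak s})\to\Gamma(W_{\mathfrak s}).$$

The bundle $W_{\mathfrak s}/\pm1$ does not depend on $\mathfrak s$. Its non-zero elements over $x$ parametrize the centered charge one instantons on $N_x$ framed by $E_x$; see Section 4.1.

### 1.2 The bubbling theorem

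Let $(\psi_n)$ be a sequence of coclosed $G_2$–structures converging to $\psi$ in $C^\infty$. Let $A_n$ be a smooth instanton for $\psi_n$ on an $\mathrm{SU}(2)$–bundle $E_n$ over a neighborhood $U$ of $P$. Let $B$ be a smooth instanton for $\psi$ on $E\to U$.

**Definition 1.4.** The sequence $(A_n)$ **bubbles with multiplicity one along $P$ with limit $B$** if the following hold:

1. $\sup_n\int_U|F_{A_n}|^2<\infty$.
2. There are isomorphisms $E_n\cong E$ over open sets exhausting $U\setminus P$ under which $A_n\to B$ in $C^\infty_{\rm loc}(U\setminus P)$.
3. For a small normal disc $\Delta$, $\int_\Delta\operatorname{tr}(F_{A_n}^2)-\operatorname{tr}(F_B^2)\to8\pi^2$.

By (2) and Stokes' theorem, (3) then holds uniformly for all normal discs of a given radius.

This is the situation of Tian's compactness theorem [Tia00] when the blow-up locus is smooth and has multiplicity one, and the limit has only removable singularities. Examples are given in [LO18]. If $P$ is unobstructed, then the implicit function theorem gives associatives $P_n\to P$ for $\psi_n$.

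**Theorem 1.5.** *Suppose that $P$ is unobstructed and that $(A_n)$ bubbles with multiplicity one along $P$ with limit $B$. Then the following hold:*

1. *There are a spin structure $\mathfrak s$ on $P$ and a non-zero smooth $\Psi\in\Gamma(W_{\mathfrak s})$ with $D_{B,\mathfrak s}\Psi=0$.*
2. *After passing to a subsequence, there are $\varepsilon_n\to0$ such that, for almost every $x\in P$, the restriction of $A_n$ to the normal disc of $P_n$ at $x$, dilated by $\varepsilon_n^{-1}$, converges to the centered framed instanton $\pm\Psi(x)$.*

The convergence in (2) is that of Proposition 4.4. No assumption is made on $B$ beyond smoothness, and $\Psi$ is allowed to have zeros.

**Remark 1.6.** Donaldson and Segal [DS11, Section 6] predicted (1) by a formal argument, assuming that the spinor has no zeros. Walpuski [Wal17] proved a converse: for torsion-free $G_2$–structures and under non-degeneracy hypotheses, a nowhere vanishing harmonic spinor gives rise to a bubbling family. Haydys [Hay17] records that the forward direction was unproved and raises the question of what role the zero set plays. A related problem for monopoles of large mass is studied in [LM26].

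**Remark 1.7.** Branched $\mathbf Z_2$ harmonic spinors do occur as limits of Seiberg–Witten monopoles with two spinors [Par24]. By Theorem 1.5, they cannot be the profile of bubbling as in Definition 1.4. At a branched spinor, the cancellation between monopoles and instantons proposed in [Hay17] therefore cannot be effected by this kind of bubbling of smooth instantons.

### 1.3 Generic absence of bubbling

Let $Y$ be closed. Denote by $\mathcal P$ the space of coclosed $G_2$–structures, with the $C^\infty$ topology. It is an open subset of the space of closed $4$–forms.

**Theorem 1.8.** *There is a subset $\mathcal W\subset\mathcal P$, contained in a countable union of smooth hypersurfaces, with the following property. If $\psi_n\to\psi\notin\mathcal W$, then no sequence of $\mathrm{SU}(2)$ instantons for $\psi_n$ bubbles with multiplicity one along an unobstructed associative with an unobstructed instanton over $Y$ as its limit. The same holds within each cohomology class of $\psi$.*

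In particular, $\mathcal W$ is meager. The tamed $G_2$–structures of [DS11] form an open subset of $\mathcal P$. For generic $\psi$, every embedded associative is unobstructed [DW19, Section 2], so the hypothesis on $P$ is then automatic.

**Remark 1.9.** These results do not settle the whole compactness problem. We do not treat singular blow-up loci, singular limits, higher multiplicity, or obstructed $B$ in Theorem 1.8.

Section 2 proves a curvature decay estimate, whose four-dimensional counterpart is due to Råde [Råd93] and Groisser and Parker [GP97]. Section 3 uses the stress–energy tensor where [WZ21] use the Lichnerowicz–Weitzenböck formula; the argument is modeled on height estimates for minimal surfaces. Sections 4 and 5 produce a continuous spinor defined up to sign. Section 6 removes the sign ambiguity using $\pi_4(S^3)=\mathbf Z_2$, the fact underlying [FR68] and [Wit82]. Section 7 proves Theorem 1.8.

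**Conventions.** We set $|\xi|^2=-\operatorname{tr}\xi^2$ on $\mathfrak{su}(2)$. The function $\chi$ is a fixed cut-off, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Constants $c>0$ may change from line to line and are independent of $n$.

Pulling back by diffeomorphisms converging to the identity, we assume that $P_n=P$ and that $N$, its metric, and its exponential map do not depend on $n$. The remaining data ($\phi$, $\nabla$, $I_i$, $f$) converge smoothly, and we suppress their dependence on $n$.

We use two standard facts about instantons, valid on balls of small radius $t$. They are due to [Pri83; Nak88; Tia00]; see [CW22] for the case $d\phi\ne0$.

- **(M)** $t^{-3}\int_{B_t(z)}|F|^2\le c\int_U|F|^2$.
- **(R)** If $t^{-3}\int_{B_t(z)}|F|^2$ is sufficiently small, then $t^4\sup_{B_{t/2}(z)}|F|^2\le ct^{-3}\int_{B_t(z)}|F|^2$, and similarly for the derivatives of $F$.

## 2 Curvature decay

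In this section, constants depend only on the geometry near $P$. Set $w_\sigma:=r_0^{-2}+\sigma^2r^{-4}$.

**Proposition 2.1.** *There are constants $K,\eta,r_*>0$ such that the following holds for $0<\varepsilon\le r_0\le r_*$. If $A$ is an instanton on $\{\varepsilon\le r\le r_0\}$ with $r^2|F_A|\le\eta$, then $|F_A|\le K\eta\,w_\varepsilon$.*

The proof relies on the following two propositions.

**Proposition 2.2.** *Let $K\ge1$, $K\eta\ll1$, and $\sigma\le r_0/\max\{4,\sqrt K\}$. Suppose that $|F_A|\le\min\{\eta r^{-2},K\eta w_\sigma\}$ for $\sigma\le r\le r_0$. For every $x_0\in P$, there is a trivialization over the part of this region lying above $B_{r_0}(x_0)\subset P$ in which the connection form satisfies*

$$|a|\le cK\eta\big(r_0^{-2}d(x_0,\cdot)+\sigma^2r^{-3}\big),\qquad\text{and}\qquad|a|\le c\sqrt K\eta/\sigma\quad\text{where }r\le2\sigma .$$

*Proof.* Use product coordinates $(x,y)$ centered at $x_0$. Denote the $dx$– and $dy$–components of $a$ by $a_x$ and $a_y$. Set $R:=\sqrt{\sigma r_0}$. On $\{r=R\}\cong B_{r_0}\times S^3_R$, we have $|F|\le\kappa:=2K\eta r_0^{-2}$.

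Trivialize along $B_{r_0}\times\{\text{north pole}\}$ by radial parallel transport in $x$. Transport this frame along one fixed meridian to the south pole. Extend from both poles along meridians to two overlapping caps. In each of the two trivializations,

$$|a_x|\le c\kappa(|x|+R)\quad\text{and}\quad|a_y|\le c\kappa R.$$

The transition function is $1$ on the fixed meridian, and its derivative obeys the same bounds. Hence it has the form $e^\xi$ with $|\xi|\le c\kappa R^2\ll1$. Cutting off $\xi$ gives a single trivialization over $\{r=R\}$ with these bounds.

Extend it by parallel transport in $r$. Then

$$|a_x|\le c\kappa(|x|+R)+c\Big|\int_R^r|F|\,ds\Big|\quad\text{and}\quad r|a_y|\le c\kappa R^2+c\Big|\int_R^rs|F|\,ds\Big|.$$

The first assertion follows from $|F|\le K\eta w_\sigma$, because both $Rr_0^{-2}$ and $R^2r_0^{-2}r^{-1}$ are at most $rr_0^{-2}+\sigma^2r^{-3}$.

For $r\le R$, the geometric mean of the two curvature bounds gives $|F|\le\sqrt{2K}\,\eta\sigma r^{-3}$. Together with $K\sigma/r_0\le\sqrt K$, this gives the second assertion. ∎

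For a $2$–form $\omega$, set $\Pi\omega:=\omega+*(\omega\wedge\phi)$. The instanton equation is $\Pi F=0$.

**Proposition 2.3.** *Let $8t\le s\le r_*$. If $\omega$ is a closed $2$–form on $B_s=B_s(z)$, then*

$$\Big(t^{-7}\!\int_{B_t}|\omega|^2\Big)^{1/2}\le c\sup_{B_{2t}}|\Pi\omega|+c\int_{B_s\setminus B_{2t}}\frac{|\Pi\omega|}{d(z,\cdot)^7}+cs^{-7}\!\int_{B_s}|\omega|.$$

*Proof.* Since $d\omega=0$, we have $d^*\omega=d^*\Pi\omega\pm*(\omega\wedge d\phi)$. Thus $L\omega=d^*\Pi\omega$, where $L$ differs from $d+d^*$ by a term of order zero. On small balls, $L$ has a fundamental solution $\Gamma$ with $|\Gamma|\le cd^{-6}$ and $|\nabla\Gamma|\le cd^{-7}$, and $\Gamma d^*$ is bounded on $L^2$.

Let $\zeta$ be a cut-off supported in $B_s$ and equal to $1$ on $B_{s/2}$. Then $\zeta\omega=\Gamma d^*(\zeta\Pi\omega)+\Gamma\mathfrak r$ with $|\mathfrak r|\le c|\nabla\zeta||\omega|$. Split $\zeta\Pi\omega$ into its parts inside and outside $B_{2t}$. Use the $L^2$ bound for the former and the kernel bounds for the remaining terms. ∎

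*Proof of Proposition 2.1.* For $\sigma\in[\varepsilon,r_0]$, set

$$k(\sigma):=\sup_{\sigma\le r\le r_0}|F|/(\eta w_\sigma).$$

This function is continuous, and $k(r_0)\le1$. We show that if $K\geq 1$ and $K\eta\ll1$, then

$$k(\sigma)\le K\quad\Longrightarrow\quad k(\sigma)\le c(\sqrt K+K^2\eta)\tag{2.4}$$

with $c$ independent of $K$ and $\eta$. Choose $K$ large and then $\eta$ small, so that the right-hand side is at most $K/2$. The proposition then follows by continuity in $\sigma$.

Since $r^{-2}\le(r_0/\sigma)w_\sigma$, we may assume that $\sigma\le r_0/\max\{4,\sqrt K\}$. Since $r^{-2}\le cw_\sigma$ for $r\le8\sigma$ and for $r\ge r_0/100$, it suffices to estimate $F$ at points $z$ with $8\sigma\le r(z)\le r_0/100$.

Apply Proposition 2.2 with $x_0=\pi(z)$. Set $\zeta:=1-\chi(r/\sigma)$ and $\omega:=d(\zeta a)$. This is a smooth closed form on $B_{r_0/4}(z)$. It satisfies $\omega=\zeta F+q$ with $q=d\zeta\wedge a-\zeta\,a\wedge a$. Hence $\Pi\omega=\Pi q$, and

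$$|q|\le c\sqrt K\eta\,\sigma^{-2}\mathbf 1_{r\le2\sigma}+cK^2\eta^2\big(r_0^{-4}d(x_0,\cdot)^2+\sigma^4r^{-6}\mathbf 1_{r\ge\sigma}\big).$$

Apply Proposition 2.3 with $t=r(z)/4$ and $s=r_0/4$. Set $C:=\sqrt K\eta+K^2\eta^2$. The terms on the right-hand side are bounded as follows.

- On $B_{2t}$, $|q|\le cCw_\sigma(z)$.
- The terms of $q$ involving $\sigma$ have integral at most $cC\sigma^2$ over each normal disc. The integral of $\min\{t^{-7},d(z,\cdot)^{-7}\}$ along $P$ is at most $ct^{-4}$. Their contribution is therefore at most $cC\sigma^2r(z)^{-4}$.
- Outside $B_{2t}$, $d(x_0,\cdot)\le cd(z,\cdot)$. So the remaining term of $q$ contributes at most $cCr_0^{-2}$.
- Since $|F|\le\eta r^{-2}$, we have $s^{-7}\int_{B_s}|\omega|\le cCr_0^{-2}$.

On $B_t$, $F=\omega-q$. Therefore (R) gives $|F|(z)\le cCw_\sigma(z)$, which is (2.4). ∎

## 3 The stress–energy tensor

From now on, assume the situation of Theorem 1.5. Fix $r_0\le r_*$ so small that $\{r\le4r_0\}\subset U$ and $r_0^2|F_B|\le\eta/2$ there. Constants may now depend on $r_0$, $B$, and the energy bound.

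**Definition 3.1.** The **bubbling scale** of $A_n$ is

$$\varepsilon_n:=\inf\{\sigma>0: r^2|F_{A_n}|\le\eta\text{ for }\sigma\le r\le r_0\}.$$

By Definition 1.4 (2), $\varepsilon_n\to0$. If $\varepsilon_n=0$, then Proposition 2.1 bounds $F_{A_n}$ uniformly. By Definition 1.4 (3), this is impossible for large $n$. Thus, dropping the index $n$,

$$|F|\le c(1+\varepsilon^2r^{-4})\quad\text{for }\varepsilon\le r\le r_0,\tag{3.2}$$

and there is a point $z$ with $r(z)=\varepsilon$ and $|F|(z)=\eta\varepsilon^{-2}$.

Denote by $H\oplus V$ the parallel transport of $TP\oplus N$ along normal geodesics. Set

$$\mathfrak e:=|F_{HV}|^2+|F_{HH}|^2\quad\text{and}\quad h:=\tfrac12r^2\chi(r/\sqrt\varepsilon).$$

This splitting agrees up to $O(r)$ with the one defined by $\nabla$. By (1.2), the component of $F\wedge\psi=0$ with four vertical factors gives

$$|F_{VV}^+|\le c(\sqrt{\mathfrak e}+r|F|).\tag{3.3}$$

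**Proposition 3.4.** *For large $n$,*

$$\int_{r\le\sqrt\varepsilon}\mathfrak e+r^2|F|^2\le c\varepsilon^2\quad\text{and}\quad\int h|F|^2\ge c^{-1}\varepsilon^2.$$

The proof relies on the following inequality for the tensor

$$S(v,w):=|F|^2\langle v,w\rangle-2\langle\iota_vF,\iota_wF\rangle .$$

**Proposition 3.5.** *For every smooth function $\varphi\ge0$,*

$$\int_{r\le\sqrt\varepsilon}\varphi\,\mathfrak e\le\int h\langle S,\nabla^2\varphi\rangle+c\int(\varphi+|\nabla\varphi|)h|F|^2+c\int_{\sqrt\varepsilon\le r\le2\sqrt\varepsilon}\varphi.$$

*Proof.* For an arbitrary $2$–form, $|F|^2\mathrm{vol}-\operatorname{tr}(F^2)\wedge\phi$ is quadratic in $\Pi F$. Keep $F$ fixed and vary $\phi$ by the flow of a compactly supported vector field $X$. Since $\Pi F=0$, this yields $\langle S,\nabla X\rangle\mathrm{vol}=\operatorname{tr}(F^2)\wedge\mathcal L_X\phi$. As $\operatorname{tr}(F^2)$ is closed,

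$$\int\langle S,\nabla X\rangle=\int\operatorname{tr}(F^2)\wedge\iota_Xd\phi.$$

Take $X=\varphi\nabla h-h\nabla\varphi$. By the symmetry of $S$,

$$\int\varphi\,\Theta\le\int h\langle S,\nabla^2\varphi\rangle+c\int|\nabla\varphi|h|F|^2,\quad\text{with}\quad\Theta:=\langle S,\nabla^2h\rangle-*\big(\operatorname{tr}(F^2)\wedge\iota_{\nabla h}d\phi\big).$$

For $\sqrt\varepsilon\le r\le2\sqrt\varepsilon$, (3.2) gives $|\Theta|\le c$.

For $r\le\sqrt\varepsilon$, the Jacobi equation gives $\nabla^2h=\mathrm{pr}_V-\langle\mathrm{II},y\rangle+O(r^2)$. Moreover, $\operatorname{tr}_VS=2|F_{HV}|^2+4|F_{HH}|^2$ and $S|_H=|F|^2g|_H+O(\mathfrak e)$. Thus

$$\langle S,\nabla^2h\rangle\ge2\mathfrak e-|F|^2\langle\operatorname{tr}\mathrm{II},y\rangle-c(r\mathfrak e+r^2|F|^2).$$

By (3.3),

$$*\big(\operatorname{tr}(F^2)\wedge\iota_{\nabla h}d\phi\big)=|F|^2d\phi(y,e_1,e_2,e_3)+O(r|F|\sqrt{\mathfrak e}+r^2|F|^2).$$

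On $3$–planes, $\phi$ is at most the volume, with equality along $P$. So the two have the same first variation along $P$, that is, $d\phi(y,e_1,e_2,e_3)=-\langle\operatorname{tr}\mathrm{II},y\rangle$. The terms linear in $y$ therefore cancel, and $\Theta\ge\mathfrak e-ch|F|^2$. ∎

*Proof of Proposition 3.4.* Use (M) where $r\le\varepsilon$ and (3.2) where $r\ge\varepsilon$. For every small ball $B_t$, this gives

$$\int_{B_t}h|F|^2\le c\varepsilon^2t^3.\tag{3.6}$$

The region $r\le2\sqrt\varepsilon$ has volume at most $c\varepsilon^2$. So Proposition 3.5 with $\varphi=1$ gives the first assertion.

For the second, set $d:=d(z,\cdot)$ and $\Phi:=(d^2+\varepsilon^2)^{-1/2}$. Since $\operatorname{tr}S=3|F|^2$ and $S\le|F|^2g$,

$$\langle S,\nabla^2\Phi\rangle\le(-3\varepsilon^2\Phi^5+c\Phi)|F|^2.$$

Apply Proposition 3.5 with $\varphi=\chi(d/s)\Phi$, where $s\geq\varepsilon$ is small. Summing (3.6) over dyadic scales gives $\int_{B_{2s}(z)}\Phi^2h|F|^2\le c\varepsilon^2s$. The last term in Proposition 3.5 is at most $c\varepsilon^2s^2$. Therefore,

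$$\varepsilon^{-3}\int_{B_{\varepsilon/2}(z)}h|F|^2\le cs^{-3}\int h|F|^2+c\varepsilon^2s.$$

On $B_{\varepsilon/2}(z)$ we have $h\ge\varepsilon^2/8$. By (R) and $|F|(z)=\eta\varepsilon^{-2}$, the left-hand side is at least $c^{-1}\varepsilon^2$. Fixing $s$ sufficiently small proves the assertion. ∎

## 4 The rescaled limit

### 4.1 Instantons of charge one

A finite energy anti-self-dual connection on $\mathbf R^4$ extends over $S^4$ [Uhl82a]. Transporting a frame at infinity along rays represents it by a $1$–form $\alpha$ on $\mathbf R^4\setminus0$ with $\iota_y\alpha=0$ and $|\alpha|=O(|y|^{-3})$ at infinity. These forms are real analytic.

Denote by $M$ the set of such forms of charge one. Set $\overline M:=M\sqcup\mathbf R^4$, where $p\in\mathbf R^4$ stands for $\alpha=0$ with energy measure $8\pi^2\delta_p$. We use the following standard facts [DK90, Section 3.4; DS11, Section 6; Wal17, Section 3].

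- There is an $\mathrm{SO}(4)\times\mathrm{SU}(2)$–equivariant identification $\overline M=\mathbf R^4\times W/\pm1$, with $W=\mathrm{Re}(S^+\otimes\mathbf C^2)$. At $(\nu,\Psi)$, the normalized energy measure has center $\nu$ and variance $|\Psi|^2$.
- $T_\alpha M=\{b\in L^2:d_\alpha^*b=0,\ d_\alpha^+b=0\}$. The $L^2$ metric is a multiple of the flat metric. The pointwise action of $I_i$ corresponds to Clifford multiplication on both factors.
- Dilations act by scalar multiplication. Their generator is $-\iota_yF_\alpha\in T_\alpha M$.

For $b\in L^2$, set

$$\mathcal Ib(t\theta):=\int_t^\infty b(\partial_r)(s\theta)\,ds\quad\text{and}\quad R_\alpha b:=b+d_\alpha\mathcal Ib.$$

By Hardy's inequality, $\|\mathcal Ib/|y|\|_{L^2}\le\|b\|_{L^2}$. The derivative of $\alpha$ in the direction $b\in T_\alpha M$ is $R_\alpha b$, because this is the representative of $b$ without radial component.

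**Proposition 4.1.** *If $\alpha\in M$, $b\in L^2$, and $R_\alpha b=0$, then $b\perp T_\alpha M$.*

*Proof.* We have $b=-d_\alpha\mathcal Ib$. Pair this with $b'\in T_\alpha M$ and integrate by parts, using cut-offs near $0$ and $\infty$ with gradient at most $c/|y|$. The error terms tend to zero because $\mathcal Ib/|y|$ and $b'$ are in $L^2$. ∎

In particular, $R_\alpha$ is injective on $T_\alpha M$. Hence the functions

$$\ell_\beta(\alpha):=\int\langle\alpha,\beta\rangle,\qquad\beta\in C_0^\infty(\mathbf R^4\setminus0),$$

separate points and tangent vectors of $M$.

### 4.2 Rescaling

Extend the isomorphism $E_n\cong E$ from $\{r=r_0\}$ inwards by radial parallel transport. Identify $E$ with $\pi^*(E|_P)$ by radial parallel transport for $B$. Then, away from $P$,

$$A_n=\pi^*(B|_P)+a_n\quad\text{with}\quad\iota_ya_n=0.$$

Pull back by $y\mapsto\varepsilon_ny$ and restrict to $\{|y|\le\varepsilon_n^{-1/2}\}\subset N$. Denote the vertical and horizontal parts of the pulled back $a_n$ by $\alpha_n$ and $\xi_n$. Denote by $b_{n,i}$ the vertical $1$–form obtained by contracting the curvature with the horizontal lift of $e_i$. Extend $b_n$ and $F_{\alpha_n}$ by zero. The norms below use the Euclidean metric on the fibers of $N$.

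**Proposition 4.2.** *The following hold, with $o(1)$ uniform:*

1. *For $|y|\ge1$, $|F_{\alpha_n}|\le c|y|^{-4}$ and $|y||\alpha_n|\le c|y|^{-2}+o(1)$.*
2. *For every $x\in P$, $\int_{N_x}\operatorname{tr}(F_{\alpha_n}^2)=8\pi^2+o(1)$.*
3. *In $L^2(N)$, $b_n$ is bounded, $F_{\alpha_n}^+\to0$, and $\sum I_ib_{n,i}-f\,\iota_yF_{\alpha_n}\to0$.*
4. *$\nabla_i\alpha_n=b_{n,i}+d_{\alpha_n}\xi_{n,i}$ and $\xi_n=\mathcal Ib_n+o(1)$.*

*Proof.* Before rescaling, $a_n$ converges away from $P$ to $B-\pi^*(B|_P)=O(r)$. So there are $\delta_n\to0$ with $\delta_n\ge\sqrt{\varepsilon_n}$ and $|a_n|\le c\delta_n$ on $\{r=\delta_n\}$. Integrating (3.2) inwards gives, for $\varepsilon\le r\le\delta_n$,

$$|a_n^{\rm hor}|\le c(\delta_n+\varepsilon^2r^{-3})\quad\text{and}\quad r|a_n^{\rm vert}|\le c(\delta_n^2+\varepsilon^2r^{-2}).$$

Together with (3.2), this proves (1). It also shows that $\xi_n=o(1)$ on $\{|y|=\varepsilon^{-1/2}\}$.

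The first identity in (4) is the mixed component of the curvature. Its radial component is $\partial_r\xi_n=-b_n(\partial_r)$, which gives the second identity.

Assertion (2) follows from Definition 1.4 (3). Indeed, by (3.2), the region $\sqrt\varepsilon\le r\le\delta$ of a normal disc carries energy at most $c(\delta^4+\varepsilon^2)$, and $\delta$ is arbitrary.

Before rescaling, $|b|\le c(\sqrt{\mathfrak e}+r|F|)$. The component of $F\wedge\psi=0$ with three vertical factors reads

$$\sum_ib_i\wedge\omega_i+f\,y^\flat\wedge F_{\rm vert}=O(r\sqrt{\mathfrak e}+r^2|F|).$$

We have $b\wedge\omega_i=-*I_ib$, and $y^\flat\wedge F=*\iota_yF$ for anti-self-dual $F$. By (3.3), therefore,

$$\Big|\sum I_ib_i-f\,\iota_yF_{\rm vert}\Big|\le cr(\sqrt{\mathfrak e}+r|F|).$$

Rescaling multiplies the squared $L^2$ norm of a vertical $1$–form by $\varepsilon^{-2}$ and preserves that of a vertical $2$–form. Since $r\le\sqrt\varepsilon$, (3) follows from Proposition 3.4 and (3.3). ∎

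### 4.3 Convergence

In a radial gauge,

$$t\,\alpha(t\theta)=T\alpha(T\theta)-\int_t^Ts\,(\iota_{\partial_r}F_\alpha)(s\theta)\,ds.\tag{4.3}$$

Hence $\|\alpha_n\|_{L^2(C)}\le c_C(1+\|F_{\alpha_n}\|_{L^2(N_x)})$ for every compact $C\subset N_x\setminus0$.

**Proposition 4.4.** *Let $x\in P$ be such that $\|F^+_{\alpha_n}\|_{L^2(N_x)}\to0$. After passing to a subsequence, there is a point of $\overline M$, with form $\alpha$ and energy measure $\mu$, such that $\alpha_n\to\alpha$ in $L^2_{\rm loc}(N_x\setminus0)$ and $|F_{\alpha_n}|^2dy\to\mu$.*

*Proof.* By Proposition 4.2 (2), the energy tends to $8\pi^2$. Let $\Sigma$ consist of $0$ and the finitely many points at which more energy concentrates than Uhlenbeck's gauge fixing theorem [Uhl82b] allows.

On small balls disjoint from $\Sigma$, we have $\alpha_n=g_n\cdot A_n'$ with $A_n'$ in Coulomb gauge and small in $W^{1,2}$. A subsequence of $A_n'$ converges weakly to a smooth anti-self-dual connection $A'$. Apply the elliptic estimate for $d^*\oplus d^+$ to a cut-off of $A_n'-A'$ and absorb the quadratic term. Since $F^+_{\alpha_n}\to0$, the convergence is strong on smaller balls.

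As $\alpha_n$ is bounded in $L^2_{\rm loc}$, the $g_n$ are bounded in $W^{1,2}$. We may assume that they converge almost everywhere. Thus $F_{\alpha_n}$ converges in $L^2_{\rm loc}(N_x\setminus\Sigma)$.

In (4.3), thin spherical shells through $\Sigma$ contribute little, by Cauchy–Schwarz. The boundary term is small for large $T$. Hence $\alpha_n$ converges in $L^2_{\rm loc}(N_x\setminus0)$ to a form $\alpha$ with $|\alpha|\le c|y|^{-3}$ for $|y|\ge1$.

The connections $A'$ patch together and extend over $S^4$ [Uhl82a]. Let $\alpha'$ be a radial form of the result, as in Section 4.1. Then $\alpha=g\cdot\alpha'$ with $\partial_rg=0$. The decay of both forms forces $g$ to be constant.

Around each $p\in\Sigma$, there are arbitrarily small spheres on which, along a subsequence, the scale-invariant $L^2$ norm of the curvature is arbitrarily small. By the usual Chern–Simons argument [DK90, Section 4.4], the energy lost at $p$ lies in $8\pi^2\mathbf Z$. By Proposition 4.2 (1), none is lost at infinity. So either $\alpha\in M$ and no energy is lost, or $\alpha=0$ and $\mu$ is a single atom. ∎

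Fix a spin structure $\mathfrak s_0$ on $P$ and set $W:=W_{\mathfrak s_0}$ and $D:=D_{B,\mathfrak s_0}$. We say that a bounded section $\Psi$ of $W/\pm1$ is of class $W^{1,2}$ if the following holds in local trivializations:

- $\Psi$ is approximately differentiable almost everywhere on $\{\Psi\ne0\}$, and $\partial\Psi\in L^2$, where we set $\partial\Psi:=0$ on $\{\Psi=0\}$.
- $G\circ\Psi\in W^{1,2}$, and the chain rule holds, for every smooth even function $G$.

**Proposition 4.5.** *After passing to a subsequence, there is a bounded section $\Psi\not\equiv0$ of $W/\pm1$ of class $W^{1,2}$ such that, for almost every $x$, $\alpha_n|_{N_x}$ converges to $(0,\Psi(x))$ as in Proposition 4.4. Moreover, $D\Psi=0$ almost everywhere.*

*Proof.* We may assume that $\|F^+_{\alpha_n}\|_{L^2(N_x)}\to0$ for almost every $x$, and that $b_n\to b$ weakly in $L^2(N)$. By Proposition 4.2 (2) and (3), the function $x\mapsto\|F_{\alpha_n}\|_{L^2(N_x)}^2$ converges to $8\pi^2$ in $L^1(P)$.

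**Step 1. The centers converge to zero.** Set

$$\nu_n(x):=\frac1{8\pi^2}\int_{N_x}\chi(2\sqrt{\varepsilon_n}|y|)\,y\,\operatorname{tr}(F_{\alpha_n}^2).$$

Define vertical vector fields $j_{n,i}$ by $\iota_{j_{n,i}}\mathrm{vol}_N=-2\operatorname{tr}(b_{n,i}\wedge F_{\alpha_n})$. The Bianchi identity gives $\nabla_i\operatorname{tr}(F_{\alpha_n}^2)=-d\,\iota_{j_{n,i}}\mathrm{vol}_N$ on the fibers. Hence, by Proposition 4.2 (1),

$$\nabla_i\nu_n=\frac1{8\pi^2}\int_{N_x}\chi(2\sqrt{\varepsilon_n}|y|)\,j_{n,i}+O(\varepsilon_n\|b_n\|_{L^2(N_x)}).$$

For anti-self-dual $F$, the map $b\mapsto j$ commutes with $I_i$ and sends $-\iota_vF$ to $|F|^2v$. So Proposition 4.2 (3) shows that $\nu_n$ is bounded in $W^{1,1}$ and that $\mathcal F\nu_n\to0$ in $L^1$. Since $P$ is unobstructed, $\nu_n\to0$ in $L^1$. We may assume that it converges almost everywhere.

**Step 2. The fibers converge.** By Proposition 4.2 (4), Hardy's inequality, and (4.3), each function $x\mapsto\ell_\beta(\alpha_n|_{N_x})$ is bounded in $W^{1,1}$, in local trivializations. We may thus assume that these functions converge almost everywhere for a countable dense set of $\beta$.

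Together with the center, they determine a point of $\overline M$. By Proposition 4.4, $\alpha_n|_{N_x}$ converges to a point $(0,\Psi(x))$ for almost every $x$. Denote its form by $\alpha$. By Proposition 4.2 (1), $\Psi$ is bounded.

The $L^1$ convergence of the fiber energies allows us to integrate over $P$. Thus $\alpha_n\to\alpha$ in $L^2_{\rm loc}(N\setminus P)$. Using (3.2) for the tails and Proposition 3.4,

$$4\pi^2\int_P|\Psi|^2=\lim_{n\to\infty}\varepsilon_n^{-2}\int h|F_{A_n}|^2>0.$$

**Step 3. The equation holds.** Since $\alpha_n$ converges strongly and $\xi_n$ converges weakly, Proposition 4.2 gives

$$\nabla_i\alpha=R_\alpha b_i\quad\text{and}\quad\sum I_ib_i=f\,\iota_yF_\alpha\tag{4.6}$$

in the sense of distributions on $N\setminus P$. In particular, $\ell_\beta(\alpha)\in W^{1,2}$.

Let $G$ be a smooth even function vanishing near $0$. On bounded sets, $G$ is a smooth function of finitely many $\ell_\beta$, because these separate points of $W/\pm1$ and separate tangent vectors away from $0$. Thus $G\circ\Psi\in W^{1,2}$, and $\Psi$ is approximately differentiable almost everywhere on $\{\Psi\ne0\}$.

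At almost every such point, let $b_i'\in T_\alpha M$ represent $\nabla_i\Psi$. The chain rule and (4.6) give $\ell_\beta(R_\alpha b_i')=\ell_\beta(R_\alpha b_i)$ for a dense set of $\beta$. By Proposition 4.1, $b_i'$ is the orthogonal projection of $b_i$ to $T_\alpha M$. Hence $|\nabla\Psi|\le c\|b\|_{L^2(N_x)}$, which is in $L^2(P)$. Cutting off near $0$ extends the chain rule to all smooth even $G$.

The projection commutes with $I_i$, and $-\iota_yF_\alpha$ represents the tangent vector $\Psi$. So the second equation in (4.6) becomes $\sum I_i\nabla_i\Psi+f\Psi=0$. ∎

## 5 Continuity of the limit

**Proposition 5.1.** *After a modification on a null set, $\Psi$ is Hölder continuous.*

This is in the spirit of Almgren's regularity theorem for multi-valued functions; see [DLS11]. We give a direct proof.

Work in normal coordinates centered at a point of $P$, with frames in which the $I_i$ are constant. Then $\Psi$ is a map to $\mathbf R^4/\pm1$, and $D_0\Psi:=\sum I_i\partial_i\Psi$ satisfies

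$$|D_0\Psi|\le c(|x||\partial\Psi|+1).\tag{5.2}$$

For $q\in\mathbf R^4$, set $d_q:=\min|\Psi\mp q|$.

**Proposition 5.3.** *For every bounded map $\Psi$ to $\mathbf R^4/\pm1$ of class $W^{1,2}$ and every test function $\varphi\geq0$,*

$$\int\varphi|\partial\Psi|^2\le\frac12\int d_q^2\sum_i\partial_i^2\varphi+\int\varphi|D_0\Psi|^2+c\int|\partial\varphi|\Big(d_q|D_0\Psi|+\frac{d_q^2}{|q|}|\partial\Psi|\Big).$$

*The constant is universal. For $q=0$, the term containing $|q|$ is omitted.*

*Proof.* For $i\ne j$, set $J_{ij}:=I_j^{-1}I_i=-J_{ji}$. Then

$$|D_0\Psi|^2=|\partial\Psi|^2+\sum_{i\ne j}\langle J_{ij}\partial_i\Psi,\partial_j\Psi\rangle.$$

A smooth even $1$–form vanishing near $0$ is, on bounded sets, a finite sum of terms $G\,dG'$ with $G$ and $G'$ even. For such forms, pull-back by $\Psi$ commutes with $d$. Apply this to $(1-\chi(|p|/\delta))\langle J_{ij}p,dp\rangle$ and let $\delta\to0$. The error is controlled by $\int_{0<|\Psi|<2\delta}|\partial\Psi|^2$, which tends to zero. Therefore,

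$$\int\varphi|\partial\Psi|^2=\int\varphi|D_0\Psi|^2+\int\sum_{i\ne j}\partial_i\varphi\,\langle J_{ij}\Psi,\partial_j\Psi\rangle.\tag{5.4}$$

Let $\bar q\in\{\pm q\}$ be nearest to $\Psi$. For $q\ne0$, set

$$G_{ij}(p):=\vartheta\big(\langle p,q\rangle/|q|^2\big)\langle J_{ij}q,p\rangle,$$

where $\vartheta$ is smooth, odd, and equal to $1$ on $[\frac12,\infty)$. This function is even in $p$.

Where $|\langle\Psi,q\rangle|\ge\frac12|q|^2$, we have $dG_{ij}=\langle J_{ij}\bar q,\cdot\rangle$. Elsewhere $d_q\ge\frac12|q|$, and both sides are at most $cd_q^2/|q|$. By antisymmetry, $\int\sum\partial_i\varphi\,\partial_j(G_{ij}\circ\Psi)=0$. We may thus replace $J_{ij}\Psi$ by $J_{ij}(\Psi-\bar q)$ in (5.4), at the cost of the term containing $|q|$.

Finally,

$$\sum_{j\ne i}\langle J_{ij}(\Psi-\bar q),\partial_j\Psi\rangle=-\tfrac12\partial_id_q^2+\langle\Psi-\bar q,I_i^{-1}D_0\Psi\rangle .$$

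Integration by parts completes the proof. ∎

*Proof of Proposition 5.1.* Set $E(s):=s^{-1}\int_{B_s}|\partial\Psi|^2+s$. We claim that there are $L\in\mathbf N$ and $s_0>0$ such that, for every center and every $s\le s_0$, there is an $l\in\{1,\dots,L\}$ with $E(2^{-l}s)\le\frac12E(s)$. Iterating this gives $E(s)\le cs^\kappa$ for some $\kappa>0$. Morrey's lemma then finishes the proof.

Suppose that the claim fails. Then there are centers and radii $s_j\to0$ with $E(2^{-l}s_j)>\frac12E(s_j)$ for $1\le l\le j$. Set $v_j(x):=E(s_j)^{-1/2}\Psi(s_jx)$ on $B_1$. Then

$$\|\partial v_j\|_{L^2}\le1\quad\text{and}\quad2^l\int_{B_{2^{-l}}}|\partial v_j|^2\ge\tfrac12-2^{-l}\quad\text{for }l\le j.$$

By (5.2) and $E(s)\ge s$, $D_0v_j\to0$ in $L^2$.

The Poincaré–Sobolev inequality for two-valued maps [DLS11] gives points $p_j$ such that the distance from $v_j$ to $\pm p_j$ is bounded in $L^4$. Pass to a subsequence. If $(p_j)$ is bounded, set $q_j:=0$. If $|p_j|\to\infty$, set $q_j:=p_j$. In both cases, $\|d_{q_j}\|_{L^4}\le C$, and the last two integrals in Proposition 5.3 tend to zero for every fixed $\varphi$.

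Take $\varphi:=\chi(4|x|)(|x|^2+4^{-L})^{-1/2}$. Then $\sum\partial_i^2\varphi\le c$ independently of $L$, and $\varphi\ge c^{-1}\sum_{l=2}^L2^l\mathbf 1_{B_{2^{-l}}}$. Letting $j\to\infty$ gives $L/2-1\le cC^2$ for every $L$. This is impossible. ∎

## 6 Proof of Theorem 1.5

Set $Z:=|\Psi|^{-1}(0)$. On the open set $P\setminus Z$, $\Psi$ lifts locally to a $W^{1,2}$ solution of $D\Psi=0$, which is smooth. It remains to understand the monodromy of these lifts.

**Proposition 6.1.** *Let $Q\subset P$ be a coordinate ball. Along every smooth loop $\gamma$ in $Q\setminus Z$, $\Psi$ lifts to $W$.*

Trivialize $N$ and $E$ over $Q$. Consider a smooth connection over a ball in $\mathbf R^4$, together with a radially parallel trivialization away from the origin. Along the ray in the direction $\theta\in S^3$, the trivialization tends to a frame $\sigma(\theta)$ at the origin. Fix $\theta_0$ and define the **clutching map** $\mathsf G\colon S^3\to\mathrm{SU}(2)$ by $\sigma(\theta)=\sigma(\theta_0)\mathsf G(\theta)$. It depends only on the connection form.

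Denote the clutching map of $\alpha_n|_{N_x}$ by $\mathsf G_n(x)$. For $x\notin Z$, denote that of $\alpha|_{N_x}$ by $\mathsf G(x)$. The proof of Proposition 6.1 relies on the following.

**Proposition 6.2.** *There are arbitrarily small translates $\gamma'$ of $\gamma$ such that a subsequence of $\mathsf G_n$ converges to $\mathsf G$ uniformly on $\gamma'\times S^3$.*

*Proof.* Denote by $T_n(v)$ the part of $\{r\le\sqrt{\varepsilon_n}\}$ lying above the $\varepsilon_n^{3/4}$–neighborhood of $\gamma+v$. By Fubini's theorem and Proposition 3.4, the integral of $\int_{T_n(v)}\mathfrak e$ over small $v\in\mathbf R^3$ is at most $c\varepsilon_n^{7/2}$. Together with Fatou's lemma, this shows that for almost every small $v$ there is a subsequence along which $\gamma':=\gamma+v$ satisfies the following:

- (a) $\varepsilon_n^{-3}\int_{T_n(v)}\mathfrak e\to0$.
- (b) $\int_{\gamma'}\|b_n\|^2_{L^2(N_x)}$ is bounded.
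- (c) The convergence in Proposition 4.5 holds almost everywhere on $\gamma'$.

For $\beta$ supported in $\{|y|>2\}$, (b) and Proposition 4.2 (1) and (4) bound $\ell_\beta(\alpha_n)$ in $W^{1,2}(\gamma')$. By (c), it converges uniformly to $\ell_\beta(\alpha)$. Thus, if $x_n\in\gamma'$ converges to $x$, then $\alpha_n|_{N_{x_n}}$ is bounded on $\{|y|>2\}$ and converges weakly there to $\alpha|_{N_x}$. It suffices to prove that, for every such sequence, a subsequence of $\mathsf G_n(x_n)$ converges to $\mathsf G(x)$.

Dilate $A_n$ by $\varepsilon_n^{-1}$ about $x_n$ in all seven directions. This gives instantons on sets exhausting $\mathbf R^3\times\mathbf R^4$, with locally bounded energy by (M). By (a) and (3.3), the components $F_{HV}$, $F_{HH}$, and $F_{VV}^+$ tend to zero in $L^2_{\rm loc}$.

Since $\operatorname{tr}(F^2)$ is closed, every limit of the energy measures is invariant under $\mathbf R^3$. It therefore has the form $dx\otimes\mu'$. By Proposition 4.2 (1) and (2), $\mu'$ has mass $8\pi^2$.

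By (R), a subsequence converges smoothly up to gauge away from $\mathbf R^3\times\Sigma$, where $\Sigma\subset\bar B_1$ is the finite set of atoms of $\mu'$. The limit is pulled back from an anti-self-dual connection $A'$ on $\mathbf R^4\setminus\Sigma$.

On $\{|y|>2\}\subset N_{x_n}$, the gauge transformations relating the convergent gauge to $\alpha_n$ are locally uniformly Lipschitz, since both connection forms are bounded. Hence a subsequence of them converges, and $A'$ is gauge equivalent to $\alpha|_{N_x}$ on this region. As $\Psi(x)\ne0$, $A'$ is not flat. So its energy is at least $8\pi^2$. This exhausts the mass of $\mu'$, and $\Sigma=\emptyset$.

Thus the connections converge smoothly up to gauge on the whole fiber. The radial trivializations converge uniformly on $\{|y|=3\}$ and therefore, by parallel transport, down to the origin. The limiting connection form lies in $M$ and agrees with $\alpha|_{N_x}$ for $|y|>2$. By analyticity, it agrees everywhere. Hence $\mathsf G_n(x_n)\to\mathsf G(x)$. ∎

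*Proof of Proposition 6.1.* Since $A_n$ is smooth, $\mathsf G_n$ is a continuous map from all of $Q$ to $\mathrm{Map}(S^3,\mathrm{SU}(2))$. Hence the loop $\mathsf G_n|_{\gamma'}$ is contractible. By Proposition 6.2, so is $\mathsf G|_{\gamma'}$, and therefore so is $\mathsf G|_\gamma$.

The group $\mathrm{SU}(2)$ acts simply transitively on the unit sphere of $W$. Write $\Psi=\pm\lambda\,q\cdot\Psi_0$ with $\lambda>0$ and $q\in\mathrm{SU}(2)$. The standard instanton is $\frac{r^2}{r^2+\lambda^2}\theta^{-1}d\theta$ in a gauge which is smooth at the origin. Its clutching map is thus an isometry $\mathsf G_0\colon S^3\to\mathrm{SU}(2)$ independent of $\lambda$. Changing the framing gives $\mathsf G=\mathrm{Ad}(q)\circ\mathsf G_0$.

If $\Psi$ does not lift along $\gamma$, then $\mathrm{Ad}(q)$ traces out the generator of $\pi_1(\mathrm{SO}(3))$. Then $\mathsf G|_\gamma$ represents the image of this generator under

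$$J\colon\pi_1(\mathrm{SO}(3))\to\pi_1(\mathrm{Map}(S^3,S^3),\mathrm{id})=\pi_4(S^3).$$

This homomorphism is an isomorphism [Whi42]. So $\mathsf G|_\gamma$ is not contractible, a contradiction. ∎

By Proposition 6.1, $\Psi$ has a smooth lift $\tilde\Psi$ over $Q\setminus Z$ for every coordinate ball $Q$. Extend it by zero. The sections $(1-\chi(|\Psi|/\delta))\tilde\Psi$ converge to $\tilde\Psi$ in $W^{1,2}$ as $\delta\to0$. Hence $\tilde\Psi$ is a weak solution of $D\tilde\Psi=0$ on all of $Q$, and it is smooth.

Since $P$ is connected and $\Psi\not\equiv0$, unique continuation for Dirac operators shows that none of these lifts vanishes on an open set. It also shows that, on each connected overlap, two lifts agree up to a constant sign. These signs form the cocycle of a real line bundle $\mathfrak l$ over all of $P$. The lifts define a non-zero element of $\ker D_{B,\mathfrak s}$ for $\mathfrak s:=\mathfrak s_0\otimes\mathfrak l$.

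This proves Theorem 1.5 (1). Assertion (2) is Proposition 4.5. ∎

## 7 Proof of Theorem 1.8

Consider the quadruples $(\psi,[B],P,\mathfrak s)$ with $B$ and $P$ unobstructed and $\ker D_{B,\mathfrak s}\ne0$. Denote by $\mathcal W$ their image in $\mathcal P$. By Theorem 1.5, $\mathcal W$ has the asserted property. It remains to cover $\mathcal W$ by hypersurfaces.

Fix such a quadruple. By the implicit function theorem, $[B]$ and $P$ extend to smooth families, parametrized by the $\psi'$ near $\psi$, which contain all nearby solutions. (This also holds for reducible $B$. One solves $*(F_A\wedge\psi')+d_A\xi=0$ in Coulomb gauge with $\xi\perp\ker d_B$, and $d\psi'=0$ forces $d_A\xi=0$.)

Restrict the resulting Dirac operators to their spectral subspaces near zero. This gives a smooth family of symmetric $m\times m$ matrices $\mathsf M(\psi')$ with $\mathsf M(\psi)=0$. The operator has a kernel precisely when $\delta(\psi'):=\det\mathsf M(\psi')$ vanishes.

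For small $\rho>0$, set

$$\beta:=\tfrac12r^2\chi(r/\rho)\,\pi^*\mathrm{vol}_P\quad\text{and}\quad\psi_t:=\psi+t\,d\beta.$$

Near $P$, $d\beta=-\mathrm{vol}_P\wedge y^\flat$. In particular, $\psi_t=\psi$ at the points of $P$. So $P$ remains associative, and its metric and the $I_i$ are unchanged. The endomorphism $T$ of Section 1.1 becomes $T+t$. Hence $\nabla$ is unchanged and $f$ becomes $f+t$.

The derivative $\dot B$ at $t=0$ solves the linearized instanton equation in Coulomb gauge with right-hand side $-F_B\wedge d\beta$. Since $|d\beta|\le c\rho$, the $W^{1,8}$ estimate gives $\|\dot B\|_{C^0}\le c\rho$ with $c$ independent of $\rho$. Therefore,

$$\frac{d}{dt}\Big|_{t=0}D_{B_t,\mathfrak s}=1+\sum_iI_i\dot B(e_i)\ge1-c\rho .$$

Fix $\rho$ so that this is positive. Denote by $\partial$ the derivative in the direction $d\beta$. Then $\partial\mathsf M(\psi)$ is positive definite, and so $\partial^m\delta\ne0$ near $\psi$. In this neighborhood,

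$$\{\delta=0\}\subset\bigcup_{j=1}^m\{\partial^{j-1}\delta=0,\ \partial^j\delta\ne0\}.$$

Each set on the right is a smooth hypersurface.

There are only countably many bundles $E$ and diffeomorphism types of $P$. So the space of quadruples is second countable, and it is covered by countably many such neighborhoods. Since $d\beta$ is exact, the argument also applies within a fixed cohomology class. ∎
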